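\documentclass[letterpaper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{claim*}{Claim}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\set}{\lbrace}{\rbrace}
\DeclarePairedDelimiter{\parens}{\lparen}{\rparen}
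\DeclareMathOperator{\meas}{m}
\DeclareMathOperator{\Var}{Var}

\title[Khintchine's theorem with a moving target]{Short proofs for Khintchine's theorem with a moving target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\psi$ be decreasing with $\sum\psi(q)=\infty$, and let $(\gamma_q)$ be a real sequence. Hauke and Ram\'irez conjectured that for almost every $\alpha$ the inequality $\norm{q\alpha-\gamma_q}<\psi(q)$ has infinitely many solutions. Michaud and Ram\'irez (2025) proved this under an extra divergence hypothesis, and also for sequences taking finitely many values. We prove their extra divergence theorem in one page, under the weaker hypothesis $\sum\psi(q)/\sqrt{\log q}=\infty$, by applying Chebyshev's inequality to a weighted count of solutions. We then give a short elementary proof of their second theorem. Strengthening one lemma of that proof yields the full conjecture.
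\end{abstract}

\maketitle

\section{Introduction}

Let $\TT=\RR/\ZZ$, with Lebesgue measure $\meas$, and write $\norm{\cdot}$ for the distance to the nearest integer. Given $\psi:\NN\to\RR_{\geq0}$ and a real sequence $\gamma=(\gamma_q)_q$, put
\[
W(\psi,\gamma)=\limsup_{q\to\infty}A_q,\qquad\text{where}\qquad A_q=\set{\alpha\in\TT:\norm{q\alpha-\gamma_q}<\psi(q)}.
\]
Thus $\alpha\in A_q$ when the rotation by $\alpha$ hits, at time $q$, a target with center $\gamma_q$ and radius $\psi(q)$. If $\sum\psi(q)$ converges, then $W(\psi,\gamma)$ is null by the Borel--Cantelli lemma. For a target that stays in place, the converse is classical.

\begin{theorem*}[Sz\"usz, \cite{Szusz}]
Let $\gamma$ be constant. Then $\meas(W(\psi,\gamma))=1$ for every decreasing $\psi$ with $\sum\psi(q)=\infty$.
\end{theorem*}

Hauke and Ram\'irez proposed that the motion of the target is irrelevant.

\begin{conjecture*}[{\cite[Conjecture~2]{HR}}]
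Sz\"usz's theorem holds for every real sequence $\gamma$.
\end{conjecture*}

Michaud and Ram\'irez \cite{MR} established two cases. We give simpler proofs of both (Theorems~\ref{thm:extra} and~\ref{thm:finite}), and then extend the second proof to the whole conjecture (Theorem~\ref{thm:full}).

\begin{remark*}[On notation]
``Decreasing'' means nonincreasing. As in \cite{MR}, $\log x$ stands for $\max\set{1,\ln x}$. The number of divisors of $q$ is $\tau(q)$. Constants implied by $\ll$ and $\asymp$ are absolute unless a subscript shows otherwise.
\end{remark*}

\subsection{Extra divergence}

The main result of Michaud and Ram\'irez, \cite[Theorem~1]{MR}, gives full measure for every $\gamma$ when $\psi$ is decreasing and
\begin{equation}\label{eq:MR}
\sum_{q=1}^\infty\frac{\psi(q)}{\sqrt{\log q}\,(\log^{(2)}q)\cdots(\log^{(k-1)}q)(\log^{(k)}q)^{1+\eps}}=\infty
\end{equation}
for some $\eps>0$ and $k\geq2$, where $\log^{(j)}$ is the $j$th iterate of $\log$. Each iterate is at least $1$, so their theorem is contained in the following one.

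\begin{theorem}\label{thm:extra}
Let $\gamma$ be any real sequence and let $\psi:\NN\to\RR_{\geq0}$ be decreasing. If
\[
\sum_{q=1}^\infty\frac{\psi(q)}{\sqrt{\log q}}=\infty,
\]
then $\meas(W(\psi,\gamma))=1$.
\end{theorem}

The proof in \cite{MR}, which is also the one adapted by Han and Rahimi \cite{HanRahimi}, builds on an argument of Yu \cite[Theorem~1.8]{Yu}. It sorts the denominators by the size of a divisor sum and treats the classes separately. It then uses Kac's central limit theorem for $\tau$ to reach \eqref{eq:MR}, and localizes to open sets in order to pass from positive to full measure.

We replace these steps with a single observation: the variance of
\[
\sum_{q\leq Q}\frac{\bone_{A_q}}{\tau(q)}
\]
is at most a constant times its mean. Chebyshev's inequality then gives full measure directly. The entire proof is Section~\ref{sec:extra}. Its only arithmetic input is the classical mean value of $1/\tau$, which \cite{MR} uses too.

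\subsection{Finitely centered target}

The second main result of \cite{MR} needs no extra divergence, but allows only finitely many centers. It also shows that one of the centers suffices.

\begin{theorem}[Michaud--Ram\'irez, {\cite[Theorem~3]{MR}}]\label{thm:finite}
Let $\NN=\pi_1\cup\dots\cup\pi_\ell$ be a partition, let $\sigma_1,\dots,\sigma_\ell$ be real numbers, viewed as constant sequences, and let $\psi:\NN\to\RR_{\geq0}$ be decreasing with $\sum\psi(q)=\infty$. Then $\meas(W(\bone_{\pi_i}\psi,\sigma_i))=1$ for some $i$.
\end{theorem}

The original proof goes through Schmidt's shifted coprimality condition and quasi-independence estimate \cite{Schmidt}, an equidistribution lemma, and a full measure criterion of Beresnevich, Hauke and Velani \cite{BHV}. We instead discard fractions $(a+\gamma_q)/q$ that lie too close to others, and bound the loss by counting lattice points in a parallelogram (Lemma~\ref{lem:fixed}). Full measure comes from restricting to denominators divisible by a large integer.

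\subsection{Arbitrary target}

Lemma~\ref{lem:fixed} is the only step of that proof in which the target must stand still. In Section~\ref{sec:full} we prove a version of it for all targets, with a smaller power saving. This gives the conjecture, with monochromatic denominators.

\begin{theorem}[Khintchine's theorem with a moving target]\label{thm:full}
Let $\gamma$ be any real sequence and let $\psi:\NN\to\RR_{\geq0}$ be decreasing with $\sum\psi(q)=\infty$. Then $\meas(W(\psi,\gamma))=1$. Moreover, every finite partition of $\NN$ has a part $\pi$ with $\meas(W(\bone_\pi\psi,\gamma))=1$.
\end{theorem}

We know of no earlier proof of Theorem~\ref{thm:full}. It implies the other two theorems, but their proofs are shorter and do not rely on it.

\subsection{Other remarks}

Several of our ideas have earlier sources. The weight $1/\tau(q)$ is suggested by the divergence criteria of \cite{Yu,MR}. Choosing weights to make a GCD sum small is the subject of work by de la Bret\`eche, Munsch and Tenenbaum \cite{BM,BMT}, although we need none of their estimates.

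Deducing a Khintchine-type theorem from a supply of separated points is the method of regular systems, due to Baker and Schmidt \cite{BS} and Beresnevich \cite{Beresnevich}. The use of periodic sets goes back to the zero-one laws of Cassels \cite{Cassels} and Gallagher \cite{Gallagher}. Ram\'irez observed that restricting to multiples of $k$ gives the pullback of another moving target problem; see \cite[Remark~4.3]{HanRahimi}. For a fixed center $\sigma$, the link between close fractions and small values of $\norm{\sigma(q-r)/\gcd(q,r)}$ is in \cite{Schmidt}, and is also central to \cite{AHR}. The graph counting in Section~\ref{sec:full} is in the manner of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}.

\section{Measure theoretic statements}

The two standard facts in this section are needed only for Theorems~\ref{thm:finite} and~\ref{thm:full}.

\begin{proposition}[Divergence Borel--Cantelli lemma, {\cite[Lemma~2.3]{Harman}}]\label{prop:BC}
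If $U_1,U_2,\ldots\subset\TT$ are measurable and $\sum\meas(U_n)=\infty$, then
\[
\meas\parens*{\limsup_{n\to\infty}U_n}\geq\limsup_{L\to\infty}\frac{\parens*{\sum_{n\leq L}\meas(U_n)}^2}{\sum_{j,n\leq L}\meas(U_j\cap U_n)}.
\]
\end{proposition}

\begin{lemma}\label{lem:periodic}
Let $W\subset\TT$ be measurable and $\kappa>0$. Suppose that for infinitely many $k\in\NN$, the set $W$ has a subset of measure at least $\kappa$ that is invariant under translation by $1/k$. Then $\meas(W)=1$.
\end{lemma}

\begin{proof}
For such $k$, every arc of length $1/k$ meets $W$ in measure at least $\kappa/k$. So $\meas(W\cap I)\geq\lfloor k\meas(I)\rfloor\kappa/k$ for every arc $I$, and in the limit $\meas(W\cap I)\geq\kappa\meas(I)$. The complement of $W$ therefore has no Lebesgue density point.
\end{proof}

\section{Number theoretic statements}

For Theorem~\ref{thm:extra} we need a formula stated by Ramanujan and proved by Wilson \cite{Wilson}: there is a constant $C>0$ such that
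\[
\sum_{q\leq x}\frac1{\tau(q)}\sim\frac{Cx}{\sqrt{\log x}}\qquad(x\to\infty).
\]
Partial summation turns it into $\sum_{q\leq x}q/\tau(q)\sim Cx^2/(2\sqrt{\log x})$. Hence
\begin{equation}\label{eq:mean}
x\sum_{q\leq x}\frac1{\tau(q)}\asymp\sum_{q\leq x}\frac q{\tau(q)}\asymp\sum_{q\leq x}\frac q{\sqrt{\log q}}\qquad(x\geq1).
\end{equation}

For the other two theorems we need only a familiar fact about lattice points.

\begin{lemma}\label{lem:pick}
Let $\theta\in\RR$ and $X,\eps>0$. The points $(h,p)\in\ZZ^2$ with
\[
\abs h\leq X\qquad\text{and}\qquad\abs{h\theta-p}\leq\eps
\]
either lie on one line through the origin or number at most $8\eps X+2$.
\end{lemma}

\begin{proof}
The origin is one of the points. If there are $n$ points and they are not collinear, then by Pick's formula their convex hull has area at least $n/2-1$. The hull lies in a parallelogram of area $4\eps X$.
\end{proof}

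\section{Extra divergence}\label{sec:extra}

For the rest of the paper, write
\[
x_{q,a}=\frac{a+\gamma_q}q\in\TT\qquad(q\in\NN,\ a\in\ZZ/q\ZZ).
\]
If $\psi(q)\leq1/2$, then $A_q$ is the disjoint union of the open arcs of radius $\psi(q)/q$ about these $q$ points, and $\meas(A_q)=2\psi(q)$. The following estimate is well known. We need it with coefficient $1$ in the main term.

\begin{lemma}[Overlap estimate]\label{lem:overlap}
If $\psi\leq1/2$, then for all $q,r\in\NN$,
\[
\meas(A_q\cap A_r)\leq\meas(A_q)\meas(A_r)+\gcd(q,r)\frac{2\psi(q)}q.
\]
\end{lemma}

\begin{proof}
Let $d=\gcd(q,r)$ and fix $t\in\RR$. As $a$ varies, $r(x_{q,a}+t)$ runs $d$ times through $q/d$ equally spaced points of $\TT$. At most $2\psi(r)q/d+1$ of these are within $\psi(r)$ of $\gamma_r$. So $x_{q,a}+t\in A_r$ for at most $2q\psi(r)+d$ values of $a$. Integrate over $\abs t<\psi(q)/q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extra}]
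Replacing $\psi$ by $\min\set{\psi,1/2}$ preserves the hypotheses, so assume $\psi\leq1/2$.

We have $\sum_{r\leq x}\gcd(q,r)\leq\sum_{d\mid q}d\lfloor x/d\rfloor\leq x\tau(q)$. Together with $uv\leq(u^2+v^2)/2$, this gives
\begin{equation}\label{eq:gcd}
\sum_{q,r\leq x}\frac{\gcd(q,r)}{\tau(q)\tau(r)}\leq\sum_{q\leq x}\frac1{\tau(q)^2}\sum_{r\leq x}\gcd(q,r)\leq x\sum_{q\leq x}\frac1{\tau(q)}.
\end{equation}

Fix $Q\in\NN$ and let $Z_Q=\sum_{q\leq Q}\bone_{A_q}/\tau(q)$. Since $2\psi(q)/q$ is decreasing, there are $c_1,\dots,c_Q\geq0$ such that
\[
\frac{2\psi(q)}q=\sum_{x=q}^Qc_x\qquad(1\leq q\leq Q).
\]
By \eqref{eq:mean}, the mean of $Z_Q$ is
\[
M_Q=\sum_{q\leq Q}\frac{2\psi(q)}{\tau(q)}=\sum_{x\leq Q}c_x\sum_{q\leq x}\frac q{\tau(q)}\asymp\sum_{x\leq Q}c_x\sum_{q\leq x}\frac q{\sqrt{\log q}}=\sum_{q\leq Q}\frac{2\psi(q)}{\sqrt{\log q}},
\]
so $M_Q\to\infty$. For the variance, apply Lemma~\ref{lem:overlap} with the larger index in the role of $q$, then \eqref{eq:gcd} and \eqref{eq:mean}:
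\[
\Var Z_Q\leq\sum_{q,r\leq Q}\frac{\gcd(q,r)}{\tau(q)\tau(r)}\sum_{x=\max\set{q,r}}^Qc_x=\sum_{x\leq Q}c_x\sum_{q,r\leq x}\frac{\gcd(q,r)}{\tau(q)\tau(r)}\ll\sum_{x\leq Q}c_x\sum_{q\leq x}\frac q{\tau(q)}=M_Q.
\]
Chebyshev's inequality gives $\meas\set{Z_Q\leq M_Q/2}\ll1/M_Q\to0$. Hence $\sup_QZ_Q=\infty$ almost everywhere, so almost every $\alpha$ lies in infinitely many $A_q$.
\end{proof}

\section{Quasi-independence from separated points}

This section reduces Theorems~\ref{thm:finite} and~\ref{thm:full} to a counting problem that does not involve $\psi$. For $0<c\leq1$, call a sequence $\gamma$ \emph{$c$-regular} if, for every $N\in\NN$, the points $x_{q,a}$ with $N<q\leq2N$ include at least $cN^2$ whose mutual distances are at least $c/N^2$.

\begin{proposition}\label{prop:regular}
Suppose that the sequences $(\gamma_{kq})_q$, $k\in\NN$, are all $c$-regular with the same $c$. Let $\psi$ be decreasing with $\sum\psi(q)=\infty$, and let $\NN=\pi_1\cup\dots\cup\pi_\ell$ be a partition. Then $\meas(W(\bone_{\pi_i}\psi,\gamma))=1$ for some $i$.
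\end{proposition}

\begin{proof}
Let $S_n$ be the separated set provided by the regularity of $\gamma$ for $N=2^n$, so that $c4^n\leq\#S_n\leq2\cdot4^n$. Let $U_n$ be the union of the open arcs about its points with radius
\[
\delta_n=\min\set*{\frac{\psi(2^{n+1})}{2^{n+1}},\frac c{2\cdot4^n}}.
\]
Then $\limsup U_n\subset W(\psi,\gamma)$. The arcs are disjoint, so $\meas(U_n)\asymp_c4^n\delta_n$, and $\sum\meas(U_n)=\infty$ by Cauchy condensation. For $j\leq n$ we have $\delta_n\leq\delta_j$, so an arc of $U_j$ meets at most $4^{n+1}\delta_j/c+1$ arcs of $U_n$. Thus
\[
\meas(U_j\cap U_n)\ll_c4^j(4^n\delta_j+1)\delta_n\ll_c\meas(U_j)\meas(U_n)+4^{j-n}\meas(U_n).
\]
Proposition~\ref{prop:BC} gives $\meas(W(\psi,\gamma))\geq\kappa$, where $\kappa>0$ depends only on $c$.

The same bound holds for the sequence $(\gamma_{kq})_q$ and the function $q\mapsto\psi(kq)$, which is again decreasing with divergent sum. Pulling back by the measure preserving map $\alpha\mapsto k\alpha$, we get $\meas(W(\bone_{k\NN}\psi,\gamma))\geq\kappa$. So for each $k$ there is an $i$ with
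\[
\meas(W(\bone_{\pi_i\cap k\NN}\psi,\gamma))\geq\kappa/\ell.
\]
This set is invariant under translation by $1/k$ and lies in $W(\bone_{\pi_i}\psi,\gamma)$. Some $i$ occurs for infinitely many $k$, and Lemma~\ref{lem:periodic} finishes the proof.
\end{proof}

To find separated points, we study pairs of denominators $q=de$, $r=df$ with a given greatest common divisor $d$. Let $1\leq D\leq E$ be real numbers, let $V=\ZZ\cap(E,2E]$, and let $(\beta_e)$ be a real sequence. Note that $\#V\leq2E$. Call a pair $(e,a)$, with $e\in V$ and $a\in\ZZ/e\ZZ$, \emph{crowded} if there are $f\in V$ and $p\in\ZZ$ such that
\begin{equation}\label{eq:crowded}
\gcd(e,f)=1,\qquad\abs{f\beta_e-e\beta_f-p}\leq\frac1D,\qquad p\equiv-fa\pmod e.
\end{equation}
Writing $p=eb-fa$, one sees that this puts $(a+\beta_e)/e$ within $1/(Def)$ of $(b+\beta_f)/f$. Let $R(\beta;E,D)$ be the number of crowded pairs. A pair is counted once, however many $f$ witness it. Trivially $R\leq4E^2$, and it is enough to save any power of $D$.

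\begin{proposition}\label{prop:separate}
Let $C_0>0$ and $0<\eta\leq1$. Suppose that
\begin{equation}\label{eq:saving}
R\bigl((\gamma_{de})_e;E,D\bigr)\leq C_0E^2D^{-\eta}\qquad\text{for all }d\in\NN\text{ and }1\leq D\leq E.
\end{equation}
Let $N,\ell\in\NN$, and let $\calQ$ be a set of at least $N/\ell$ integers in $(N,2N]$. Then the points $x_{q,a}$ with $q\in\calQ$ include at least $cN^2$ whose mutual distances are at least $c/N^2$, where $c\in(0,1]$ depends only on $C_0,\eta,\ell$.
\end{proposition}

\begin{proof}
There are at least $N^2/\ell$ labels $(q,a)$ with $q\in\calQ$. Given $0<\eps<1$, call two labels $(q,a)$ and $(r,b)$ \emph{close} if $\norm{x_{q,a}-x_{r,b}}<\eps/(4N^2)$. In that case write $d=\gcd(q,r)$, $q=de$, $r=df$. Choosing suitable integer representatives $a,b$ and multiplying by $def\leq4N^2/d$, we find
\[
\abs{f\gamma_{de}-e\gamma_{df}-(eb-fa)}<\eps/d.
\]

Discard every label $(q,a)$ that is close to some $(r,b)$ with $d\leq\eps N$. For such a label, $(e,a\bmod e)$ is crowded for the sequence $(\gamma_{de})_e$, with $E=N/d$ and $D=\min\set{d/\eps,N/d}$. Given $d$, each crowded pair accounts for at most $d$ labels. By \eqref{eq:saving}, the number discarded is at most
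\[
\sum_{d\leq\eps N}d\cdot C_0\frac{N^2}{d^2}\parens*{\Bigl(\frac\eps d\Bigr)^\eta+\Bigl(\frac dN\Bigr)^\eta}\ll_\eta C_0\eps^\eta N^2.
\]
Fix $\eps=\eps(C_0,\eta,\ell)$ so small that at least $N^2/(2\ell)$ labels survive.

A survivor $(q,a)$ can be close to $(r,b)$ only if $d>\eps N$, and then $r=qf/e$ with $e,f<2/\eps$. Each $r$ allows at most one $b$, because the points $x_{r,b}$ are at least $1/(2N)$ apart. So a survivor is close to at most $4/\eps^2$ labels, itself included. Choosing greedily, we obtain at least $\eps^2N^2/(8\ell)$ survivors of which no two are close. Take $c=\eps^2/(8\ell)$.
\end{proof}

\section{Finitely centered target}

For a constant sequence, the saving comes straight from Lemma~\ref{lem:pick}.

\begin{lemma}\label{lem:fixed}
If $\beta_e=\sigma$ for all $e$, then $R(\beta;E,D)\leq20E^2/D$ for $1\leq D\leq E$.
\end{lemma}

\begin{proof}
In \eqref{eq:crowded} put $h=f-e$. Then $0<\abs h\leq E$ and $\abs{h\sigma-p}\leq1/D$, and the triple $(e,h,p)$ determines $a$. If there are at most $8E/D+2\leq10E/D$ such points $(h,p)$, we are done.

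Otherwise, by Lemma~\ref{lem:pick}, $p/h$ always equals the same reduced fraction $j/k$. Since $k$ divides $f-e$, it is coprime to $e$. Reducing $kp=j(f-e)$ modulo $e$ and cancelling $f$ gives $ka\equiv-j\pmod e$. So $e$ alone determines $a$, and $R\leq2E\leq2E^2/D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
By Lemma~\ref{lem:fixed}, constant sequences satisfy \eqref{eq:saving} with $C_0=20$ and $\eta=1$. A sequence with at most $\ell$ values agrees with a constant sequence on a set $\calQ$ of at least $N/\ell$ integers in $(N,2N]$. Applying Proposition~\ref{prop:separate} to that constant sequence, for each $N$, we see that every sequence with at most $\ell$ values is $c$-regular, with $c$ depending only on $\ell$. Now set $\gamma_q=\sigma_i$ for $q\in\pi_i$, and apply Proposition~\ref{prop:regular}.
\end{proof}

\section{Arbitrary target}\label{sec:full}

It remains to prove \eqref{eq:saving} for all sequences. We keep the notation $V=\ZZ\cap(E,2E]$. We regard a set $H\subset V\times V$ as a bipartite graph and write $H(e)=\set{f:(e,f)\in H}$. The first lemma finds two vertices, at roughly a prescribed distance, with many common neighbors.

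\begin{lemma}\label{lem:pair}
Let $J,h\in\NN$ with $Jh\leq E$, and let $H\subset V\times V$ have at least $12E^2/J$ edges. Then there are $e,e'\in V$ with
\[
h\leq e-e'<Jh\qquad\text{and}\qquad\#(H(e)\cap H(e'))\geq E/J^2.
\]
\end{lemma}

\begin{proof}
Cut $V$ into at most $3E/(Jh)$ blocks of at most $Jh$ consecutive integers, and split each block into residue classes modulo $h$. This gives at most $3E/J$ classes, each with at most $J$ elements. For one class $T$ we have $\sum_{e\in T}\#H(e)\geq4E$. The union of these sets $H(e)$ has at most $2E$ elements, so the sizes of their pairwise intersections add up to at least $2E$. There are fewer than $J^2$ pairs.
\end{proof}

A linear sequence $\beta_f=fs$ gives a translate of the homogeneous problem, and so has few crowded pairs. Assuming that there are many, we will attach a real ``slope'' $s_f$ to many $f$, and show that the spread of these slopes can be neither small nor large. The exponent below is not optimized.

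\begin{lemma}\label{lem:moving}
For every real sequence $\beta$ and all $1\leq D\leq E$, we have $R(\beta;E,D)\ll E^2D^{-1/80}$.
\end{lemma}

\begin{proof}
Let $K=\lfloor D^{1/80}\rfloor$ and $J=K^{19}$, so that
\[
E\geq D\geq K^{80}=K^4J^4.
\]
By the trivial bound we may assume $K\geq2000$. We suppose that $R\geq E^2/K$ and derive a contradiction.

For each crowded pair $(e,a)$, choose one $f$ as in \eqref{eq:crowded} and draw the edge $(e,f)$. Since $D>2$, the edge determines $p=p(e,f)$, and therefore $a=a(e,f)$. We obtain a graph $G\subset V\times V$ with at least $E^2/K$ edges in which, for each $e$, the residues $a(e,f)$ with $f\in G(e)$ are distinct. Delete all edges $(e,f)$ whose endpoint $f$ has degree less than $E/(4K)$. At least $E^2/(2K)\geq12E^2/K^2$ edges remain, and we still call the graph $G$.

\subsubsection*{Step 1: Slopes}
Lemma~\ref{lem:pair}, with $K^2$ in place of $J$ and with $h=1$, gives $e_0,e_1$ such that $k=e_0-e_1$ satisfies $1\leq k<K^2$ and the set $B=G(e_0)\cap G(e_1)$ has at least $E/K^4$ elements. For $f\in B$ put
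\[
b_f=p(e_0,f)-p(e_1,f)\qquad\text{and}\qquad s_f=\frac{k\beta_f+b_f}f.
\]
Subtracting two instances of \eqref{eq:crowded} gives $f\abs{\beta_{e_0}-\beta_{e_1}-s_f}\leq2/D$. Hence
\begin{equation}\label{eq:spread}
\abs{s_f-s_{f'}}\leq\frac4{DE}\qquad(f,f'\in B).
\end{equation}
For $(e,f)\in G$ with $f\in B$, define the integer $P(e,f)=kp(e,f)-eb_f$. Multiplying the inequality in \eqref{eq:crowded} by $k$ gives
\begin{equation}\label{eq:edge}
\abs{f(k\beta_e-es_f)-P(e,f)}\leq k/D.
\end{equation}
Also $P(e,f)\equiv-kfa(e,f)\pmod e$. So if $P(e,f)/f=P(e,f')/f'$, then $ka(e,f)\equiv ka(e,f')\pmod e$, because $ff'$ is coprime to $e$. As the residues $a(e,f)$ are distinct,
\begin{equation}\label{eq:few}
\text{for fixed $e$, at most $k$ values of $f$ share the same ratio $P(e,f)/f$.}
\end{equation}

\subsubsection*{Step 2: Two extreme slopes}
Let $t_e=\#(G(e)\cap B)$. Every $f\in B$ has degree at least $E/(4K)$, so $\sum_et_e\geq E^2/K^6$. Consider the quadruples $(e,f_1,f,f_2)$, repetitions allowed, with
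\[
f_1,f,f_2\in G(e)\cap B\qquad\text{and}\qquad s_{f_1}\leq s_f\leq s_{f_2}.
\]
Their number is at least $\frac16\sum_et_e^3$, which is at least $E^4/(24K^{18})$ by H\"older's inequality. So some pair $(f_1,f_2)$ occurs in at least $E^2/(96K^{18})\geq12E^2/J$ of them. Fix this pair, let $H\subset G$ consist of the corresponding edges $(e,f)$, and put
\[
w=s_{f_2}-s_{f_1}\geq0.
\]
By construction, every nonempty $H(e)$ contains both $f_1$ and $f_2$.

\begin{claim*}
Let $F$ be a subset of some $H(e)$, with $\#F\geq E/J^2$. Suppose that $\theta\in\RR$, $n\in\NN$ and integers $P_f$ satisfy
\begin{equation}\label{eq:claim}
nw\leq\frac2{J^3E}\qquad\text{and}\qquad\abs{f(\theta-ns_f)-P_f}\leq\frac{2k}D\quad(f\in F).
\end{equation}
Then $P_f/f$ is constant on $F$.
\end{claim*}

Indeed, for $f\in F$ we have
\[
\abs{f(\theta-ns_{f_1})-P_f}\leq2k/D+2Enw\leq5/J^3.
\]
Since $\#F\geq E/J^2>80E/J^3+2$, Lemma~\ref{lem:pick} with $X=2E$ puts all the points $(f,P_f)$ on one line through the origin.

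\subsubsection*{Step 3: Small spread}
Suppose $w\leq1/(J^3E^2)$. Choose $e$ with $\#H(e)\geq6E/J$. By \eqref{eq:edge}, the claim applies with $F=H(e)$, $\theta=k\beta_e$, $n=e$ and $P_f=P(e,f)$. So $P(e,f)/f$ is constant on $H(e)$. Since $6E/J>k$, this contradicts \eqref{eq:few}.

\subsubsection*{Step 4: Large spread}
Suppose $w>1/(J^3E^2)$, and put $y=1/(J^4Ew)$. Then $y<E/J$, while \eqref{eq:spread} gives $y\geq D/(4J^4)\geq1$. Apply Lemma~\ref{lem:pair} to $H$ with $h=\lfloor y\rfloor\geq y/2$. We obtain $e,e'$ such that $F=H(e)\cap H(e')$ has at least $E/J^2$ elements and $n=e-e'$ satisfies
\begin{equation}\label{eq:scale}
\frac1{2J^4E}\leq nw\leq\frac1{J^3E}.
\end{equation}
Subtracting two instances of \eqref{eq:edge} shows that \eqref{eq:claim} holds with $\theta=k(\beta_e-\beta_{e'})$ and $P_f=P(e,f)-P(e',f)$. Both $f_1$ and $f_2$ lie in $F$, so the claim gives $P_{f_1}/f_1=P_{f_2}/f_2$. By \eqref{eq:claim}, this common value is within $2k/(DE)$ of both $\theta-ns_{f_1}$ and $\theta-ns_{f_2}$. Therefore $nw\leq4k/(DE)$. Comparing with \eqref{eq:scale}, we get
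\[
D\leq8kJ^4<8K^{78}<K^{80},
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
By Lemma~\ref{lem:moving}, every real sequence satisfies \eqref{eq:saving} with $\eta=1/80$ and an absolute constant $C_0$. Proposition~\ref{prop:separate}, with $\ell=1$, shows that every real sequence is $c$-regular for an absolute constant $c$. Proposition~\ref{prop:regular} gives the statement about partitions, and the partition with one part gives $\meas(W(\psi,\gamma))=1$.
\end{proof}

\end{document}
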